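\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\ra}{\longrightarrow}
\newcommand{\cO}{{\cal O}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cS}{{\cal S}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Nrd}{{\rm Nrd}}
\begin{document}

\begin{center}
{\bf NORI'S QUESTION ON RATIONAL CURVES \\
IN POSITIVE CHARACTERISTIC}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\par\bigskip

In 1983 M. V. Nori proved a Lefschetz theorem for the normalization of a
curve \cite{N}. Let $X$ be a smooth complex projective surface and let
$C \subset X$ be an irreducible curve whose singularities are $\delta$ nodes.
If $C^2 > 2\delta$, then the fundamental group of the normalization of $C$
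has an image of finite index in $\pi_1(X)$. For a rational curve this means
that $\pi_1(X)$ is finite. In the same paper Nori asked whether positivity
alone is enough: {\em must a smooth projective surface which contains a
rational curve of positive self-intersection have a finite fundamental
group?} He worked over $\C$, but with the \'etale fundamental group the
question has a meaning over any algebraically closed field.

The answer is positive for complex surfaces with a hyperelliptic fibration
\cite{GPP} and for those with a linear fundamental group (\cite{EKPR}, see
also \cite{LR}). It would be positive for all complex surfaces if the
Shafarevich conjecture on holomorphic convexity were true. That conjecture was
recently disproved by means of a connected union of rational curves whose
fundamental group has infinite image \cite{OAI}. This union lies in a fibre
of a map to a curve, so it supports no divisor of positive self-intersection.

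In this paper we show that the answer is negative in every characteristic
$p > 0$. There are smooth projective surfaces with infinite \'etale
fundamental group which contain an {\em ample irreducible nodal rational
curve} (see theorem 3 in section 2). In the other direction we prove, in all
characteristics, that the answer is positive for a nodal curve with
$$
C^2 > 2\delta - 2\sqrt{2\delta - 1}
$$
(theorem 2). The earlier criteria in terms of $C^2$ and $\delta$ that we know
require $2\delta - C^2$ to be bounded above by a constant. Our examples have
$C^2 \ge 2\delta - c\sqrt{\delta}$, so in characteristic $p$ the order of the
second term is exact. We do not decide the question over $\C$ outside the
range of theorem 2.

Reducible configurations of the kind we need are well known. The supersingular
locus of a Hilbert modular surface at an inert prime $p$ consists of two
families of projective lines \cite{BG}. The same holds for quaternionic
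Shimura surfaces, where the lines have self-intersection $-2p$ and their
incidence is given by a Hecke operator \cite{TX}. In section 1 we carry this
picture over to the surfaces of Drinfeld's shtukas. There $p$ can be replaced
by an arbitrarily large power of $p$ while the number of lines stays bounded.
The Hodge index theorem then forces the sum of just two lines, one from each
family, to be ample. In section 2 we identify the two families by a free
action of a finite group, which leaves a single curve.

\section{Surfaces of Shtukas}

We first fix the arithmetic data. Let $p$ be a prime, $k$ an algebraic closure
of $\F_p$, $B$ the projective line over $\F_p$, and $K = \F_p(t)$. The
involution $\iota: t \mapsto 1 - t$ of $B$ fixes $\infty$. By the Chebotarev
theorem it moves infinitely many closed points. Choose eight distinct closed
points
$$
u_1,\ \iota u_1,\ u_2,\ \iota u_2,\qquad w_1,\ \iota w_1,\ w_2,\ \iota w_2,
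$$
different from $t = 0$, and let $\Sigma$ consist of the first four. Take the
quaternion algebra over $K^{\iota}$ ramified exactly at the two places below
$\Sigma$, and a maximal order in it over the curve $B/\iota$. Let $D$ and
$\cD$ be their inverse images on $B$. The two places split in $K$. Hence $D$
is a division algebra ramified exactly at $\Sigma$, the order $\cD$ is
maximal, and $\iota$ acts on both.

The only variable parameter will be an integer $f$. It is a power of 2,
greater than the degrees of the eight points. Put $Q = p^f$ and choose
$x \in k$ with
$$
x^Q = 1 - x \ne x .
$$
This is possible since the equation $x^Q + x = 1$ has $Q$ distinct roots. Then
$x \in \F_{Q^2} - \F_Q$, and every proper subfield of $\F_{Q^2}$ lies in
$\F_Q$. So $x$ lies over a closed point $v \in B$ of degree $2f$. We write
$$
x_i = x^{p^i} \quad (i \in \Z/2f), \qquad x' = x_f = \iota x .
$$

Let $S$ be a scheme over $\F_p$ with Frobenius map $\Fr$. A $\cD$-{\em bundle}
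on $B \times S$ is a right module over the inverse image of $\cD$ which is
locally free of rank one. Its degree is the degree of the underlying vector
bundle of rank 4 on the fibres over $S$. We put
$\tau E = ({\rm id} \times \Fr)^*E$. Applying the reduced norm to the
transition functions of $E$ we get a line bundle $\det E$. It has degree 0 if
$\deg E = \deg \cD$.

A {\em level} is a non-empty finite subscheme $N \subset B$ disjoint from
$\Sigma \cup \{v, \infty\}$. A level structure on $E$ is a generator $\eta$ of
the $\cD$-module $E|_{N \times S}$. The group
$G_N = H^0(N, \cD)^* \cong GL_2(\cO_N)$ acts on the level structures.

\medskip
{\sc Definition 1}. For a $k$-scheme $S$ let $Y_N(S)$ be the groupoid of
triples $(E, \varphi, \eta)$, where
$$
\begin{array}{ll}
E & \mbox{is a $\cD$-bundle on $B \times S$ with $\deg E = \deg \cD$}, \\
\varphi: \tau E \ra E(\infty) & \mbox{is $\cD$-linear, and its cokernel is
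the sum of two} \\
 & \mbox{rank 2 vector bundles on $x \times S$ and $x' \times S$}, \\
\eta & \mbox{is a level structure with $\varphi(\tau\eta) = \eta$}.
\end{array}
$$

The general facts about shtukas which we use are the following.

\begin{theorem}{\rm \cite{D, Laf, Lau}}.
\begin{quotation}
i) $Y_N$ is a Deligne--Mumford stack, smooth of pure dimension 2 over $k$.
For $N \subset N'$ the map $Y_{N'} \ra Y_N$ is a torsor under the finite group
$\ker(G_{N'} \ra G_N)$.

ii) $Y_N$ is proper over $k$.

iii) The stack of triples $(F, \psi, \eta)$, where $F$ is a $\cD$-bundle,
$\psi: \tau F \ra F$ is an isomorphism and $\eta$ is a level structure with
$\psi(\tau\eta) = \eta$, is the disjoint union of the classifying stacks of
the finite groups ${\rm Aut}(F_0, \eta_0)$. Here $(F_0, \eta_0)$ runs through
the classes of $\cD$-bundles with level structure on $B$ itself.
\end{quotation}
\end{theorem}

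To compare with the references, replace $\varphi$ by $(t-x)^{-1}\varphi$ and
multiply $\eta$ by a suitable unit of $\cO_N \otimes k$, which exists by
Lang's theorem. Then $Y_N$ becomes the stack of $\cD$-shtukas of rank one and
fixed degree with pole $x$ and zero $x'$. For i) and iii) see
\cite[ch.~I, \S\S 2, 3]{Laf}. Claim ii) is a case of Lau's criterion
\cite{Lau}, see also \cite{CKP}. For a quaternion algebra, with one simple
pole and one simple zero outside $\Sigma$, the criterion reads
$\#\Sigma/2 > 1$.

\begin{lemma}
$Y_N$ is a smooth projective surface, possibly disconnected.
\end{lemma}
{\sc Proof}. Let $\alpha$ be an automorphism of a geometric point
$(E, \varphi, \eta)$. The reduced trace and norm of $\alpha - 1$ are regular
functions on the projective line which vanish on $N$. Thus
$(\alpha - 1)^2 = 0$. If $\alpha \ne 1$, then $L = \ker(\alpha - 1)$ is a
$\cD$-stable subbundle of rank 2, and $\varphi$ identifies $\tau L$ with $L$
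near $u = u_1$. By Lang's theorem the $\varphi$-invariants of
$L/{\mathfrak m}_u^nL$ form a free $\cO_u/{\mathfrak m}_u^n$-module of rank 2.
In the limit we get an action of the division algebra $D \otimes K_u$ on a
$K_u$-space of dimension 2, which is impossible.

So $Y_N$ is a smooth proper algebraic space of dimension 2. Such a space is a
projective scheme \cite[ch.~V, \S 4]{Kn}.

\medskip
Choose an idempotent $e$ of rank one in $\cD|_v \cong M_2(\F_{Q^2})$ and put
$$
V_i(E) = (E|_{x_i \times S})\,e .
$$
This is a vector bundle of rank 2 on $S$, and $V_i(\tau E) = \Fr^*V_{i-1}(E)$.
By Morita equivalence its submodules correspond to the $\cD$-submodules of
$E|_{x_i \times S}$.

Let $m \subset V_i(E)$ be a line subbundle. The {\em lower modification} of
$E$ along $m$ is the subsheaf $F$ of sections whose value at $x_i$ lies in the
submodule corresponding to $m$. It is a $\cD$-bundle of degree $\deg E - 2$.
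Put $\ell = \ker(V_i(F) \ra V_i(E))$. Then $m \cong V_i(F)/\ell$, and near
$x_i$ the sheaf $(t - x_i)E$ is the lower modification of $F$ along $\ell$. So
the pairs $(E, m)$ and $(F, \ell)$ determine each other. We call $E$ the
{\em upper modification} of $F$ along $\ell$.

For a point of $Y_N$ the map $\varphi$ induces maps
$\varphi_i: \Fr^*V_{i-1}(E) \ra V_i(E)$. They have constant rank one for
$i = 0, f$ and are isomorphisms for the other $i$.

\medskip
{\sc Definition 2}. Let $\lambda \subset V_0(E)$ and
$\lambda' \subset V_f(E)$ be the images of $\varphi_0$ and $\varphi_f$. They
are line bundles on $Y_N$. Composing the Frobenius pull-backs of
$\varphi_1, \dots, \varphi_f$, and likewise those of
$\varphi_{f+1}, \dots, \varphi_{2f}$, we get maps
$$
\beta: \lambda^{\otimes Q} \ra \lambda', \qquad
\beta': \lambda'^{\otimes Q} \ra \lambda .
$$
Let $Z$ and $Z'$ be their zero schemes.

\medskip
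The maps $\beta$ and $\beta'$ are analogues of the partial Hasse invariants.
The schemes $Z$ and $Z'$ do not depend on the choice of $e$. They are
$G_N$-invariant and compatible with a change of level.

\begin{lemma}
The tangent bundle of $Y_N$ is isomorphic to
$\lambda^{\otimes 2} \oplus \lambda'^{\otimes 2}$.
\end{lemma}
{\sc Proof}. The bundle $E(\infty)$ is the upper modification of $\tau E$
along $\kappa = \ker\varphi_0$ and $\kappa' = \ker\varphi_f$. The Frobenius
map of a square-zero extension of $S$ factors through $S$. Hence, in a first
order deformation of $(E, \varphi, \eta)$, the pair $(\tau E, \tau\eta)$
deforms trivially. The deformation is therefore the same thing as a
deformation of the lines $\kappa$ and $\kappa'$, the level structure being
determined by $\eta = \varphi(\tau\eta)$. So the tangent bundle is
${\rm Hom}(\kappa, \lambda) \oplus {\rm Hom}(\kappa', \lambda')$.

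For the universal bundle $E$ the line bundle $\det E$ has degree 0 on the
fibres of $B \times Y_N \ra Y_N$, so it comes from $Y_N$. It is trivial,
because $\det\eta$ trivializes it along $N$. Thus all the bundles
$\Lambda^2V_i(E)$ are trivial. This gives $\kappa \cong \lambda^{-1}$ and
$\kappa' \cong \lambda'^{-1}$.

\medskip
Let $\cS_N$ be the set of classes of $\cD$-bundles with level structure
$(F_0, \eta_0)$ on $B$ such that $\deg F_0 = \deg\cD - 2f$. It is not empty,
as one sees by modifying $\cD$ at $\infty$. Let $U_N$ be the group of units of
the adelic completion of $\cD$ which are congruent to 1 modulo $N$, and let
$\varpi$ be a uniformizer at $\infty$. The classes of all pairs
$(F_0, \eta_0)$ form the set $D^* \backslash D_{\A}^* / U_N$. Since $D$ is a
division algebra, we have \cite[ch.~III, \S 1]{V}
\begin{equation}
\#\cS_N \le h_N := \#(D^* \backslash D_{\A}^* / U_N\varpi^{\Z}) < \infty .
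\end{equation}
{\em The number $h_N$ does not depend on $f$}.

The pairs $(F_0, \eta_0)$ have no non-trivial automorphisms. Indeed,
${\rm End}(F_0)$ is a finite subring of $D$, hence a field, and so an
endomorphism vanishing on $N$ is zero.

\begin{prop}
The scheme $Z$ is a disjoint union of projective lines indexed by $\cS_N$.
Each of these lines $R$ meets $Z'$ in a reduced scheme of $Q^2 + 1$ points,
and
$$
\lambda . R = 1, \qquad \lambda' . R = -Q, \qquad R^2 = -2Q .
$$
\end{prop}
{\sc Proof}. By Lang's theorem there is a unit $\gamma \in \cO_N \otimes k$
with $\tau\gamma = (t - x')\gamma$. We fix it.

{\bf Step I}. Let $(E, \varphi, \eta)$ be an $S$-point of $Z$. Put
$\lambda_0 = \lambda$ and $\lambda_i = \varphi_i(\Fr^*\lambda_{i-1})$ for
$0 < i < f$. Let $F$ be the lower modification of $E$ along
$\lambda_0, \dots, \lambda_{f-1}$. We claim that
$$
\varphi(\tau F) = F(\infty - x').
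$$
Near $x_0$ we have $\tau F = \tau E$, and $\varphi(\tau E) = F$ by the
definition of $\lambda$. Near $x_i$ with $0 < i < f$ the claim is the
definition of $\lambda_i$. Near $x_f$ the sheaf $\tau F$ is the lower
modification of $\tau E$ along $\Fr^*\lambda_{f-1}$. The equation $\beta = 0$
says that this line is $\ker\varphi_f$, so there
$\varphi(\tau F) = (t - x')E = (t - x')F$. At the other points nothing has
changed.

Thus $\psi = (t - x')^{-1}\varphi$ is an isomorphism $\tau F \ra F$, and it
preserves the level structure $\gamma\eta$. By theorem 1 iii), on a connected
$S$ the triple $(F, \psi, \gamma\eta)$ comes from a unique element
$(F_0, \eta_0) \in \cS_N$, by a unique isomorphism. The bundle $E$ is the
upper modification of $F$ along some lines $\ell_0, \dots, \ell_{f-1}$. Since
$\varphi$ is an isomorphism at $x_1, \dots, x_{f-1}$, they satisfy
\begin{equation}
\ell_i = \psi(\Fr^*\ell_{i-1}).
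\end{equation}

{\bf Step II}. Conversely, let $(F, \psi)$ be the inverse image of $F_0$ on
$B \times S$, where $(F_0, \eta_0) \in \cS_N$. Take any line subbundle
$\ell_0 \subset V_0(F)$ and define $\ell_1, \dots, \ell_{2f}$ by (2). Let $E$
be the upper modification of $F$ along $\ell_0, \dots, \ell_{f-1}$, and put
\begin{equation}
\varphi = (t - x')\psi, \qquad \eta = \gamma^{-1}\eta_0 .
\end{equation}
The map $\psi$ identifies $\tau E$ with the upper modification of $F$ along
$\ell_1, \dots, \ell_f$. Hence $\varphi: \tau E \ra E(\infty)$ is an
isomorphism outside $x$ and $x'$. Near $x$ its image is $F$. Near $x'$ its
image is the lower modification of $F = E$ along $\ell_f$. So we have a point
of $Y_N$ with
\begin{equation}
\lambda = V_0(F)/\ell_0, \qquad \lambda' = \ell_f .
\end{equation}
For $0 \le i < f$ the line $\lambda_i$ is the image of $V_i(F)$, and
$\varphi(\tau F)$ vanishes at $x'$. Therefore $\beta = 0$. The two
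constructions are inverse to each other. Thus $Z$ is the disjoint union of the
lines $R = \PP(V_0(F_0 \otimes k))$.

{\bf Step III}. On $R$ the bundle $\ell_0$ is $\cO(-1)$, and (4) gives the
degrees of $\lambda$ and $\lambda'$. The divisor $Z$ has the class
$\lambda' - Q\lambda$, so $R^2 = Z . R = -2Q$.

At $x_f, \dots, x_{2f-1}$ we have $E = F$. Hence, up to a non-zero constant,
the restriction of $\beta'$ to $R$ is the composition
$$
\ell_{2f} \subset V_0(F) \ra V_0(F)/\ell_0 .
$$
The space $V_0(F_0 \otimes k)$ is defined over the residue field $\F_{Q^2}$ of
$v$, and $\ell_0 \mapsto \ell_{2f}$ is the corresponding Frobenius map. In any
affine coordinate $z$ on $R$ defined over this field the composition is
$z^{Q^2} - z$. So its zeros are simple, and they are the $Q^2 + 1$ rational
points of $R$. This proves the proposition.

\medskip
Next we need to know which lines lie in the same connected component. Let
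$y = (E, \varphi, \eta) \in Y_N(k)$, and choose a basis of the trivial line
bundle $\det E$. In this basis $\det\eta$ is a unit
$\varepsilon \in \cO_N \otimes k$. We denote its class by
$$
d(y) \in (\cO_N \otimes k)^*/k^* .
$$
For $g \in G_N$ we have $d(yg) = d(y)\,\Nrd(g)$.

\begin{lemma}
If $y_0, y_1 \in Z(k)$ and $d(y_0) = d(y_1)$, then $y_0$ and $y_1$ lie in the
same connected component of $Y_N$. In particular, the subgroup
$SL_2(\cO_N) \subset G_N$ preserves every component which meets $Z$.
\end{lemma}
{\sc Proof}. We use strong approximation, as is usual for supersingular loci.
Let $y_j$ lie on the line $R_j$ with index $(F_j, \eta_j) \in \cS_N$.

{\bf Step I}. In the notation of the previous proof,
$$
(\det F, \det(\gamma\eta)) =
((\det E)(-x_0 - \dots - x_{f-1}),\ \gamma^2\det\eta).
$$
So the two pairs $(\det F_j, \det\eta_j)$ are isomorphic over $k$. They are
isomorphic over $\F_p$ as well, because $\cO_N^* \cap k^* = \F_p^*$.

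Represent $(F_j, \eta_j)$ by $g_j \in D_{\A}^*$. The reduced norm maps $D^*$
onto $K^*$, and maps $U_N$ onto the group of unit ideles congruent to 1 modulo
$N$. So we can choose the representatives with $\Nrd(g_1g_0^{-1}) = 1$. The
algebra $D$ is split at $v$. By the strong approximation theorem
\cite[ch.~III, \S 4]{V} we get $g_1 \in D^*g_vg_0U_N$, where $g_v$ is an
element of reduced norm 1 concentrated at $v$. Thus we may assume that the two
pairs coincide outside $v$, and that at $v$ they correspond to two lattices of
equal volume in $K_v^2$.

The tree of lattices is connected. So these lattices can be joined by a chain
of lattices in which any two neighbours have colength one in a common lattice.
It is therefore enough to treat the case where $F_0, F_1 \subset P$ for a
$\cD$-bundle $P$ on $B$, the quotients are simple $\cD$-modules at $v$, and
$\eta_0 = \eta_1$.

{\bf Step II}. Take a variable line $m_f \subset V_f(P \otimes k)$ and put
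$m_i = \psi(\Fr^*m_{i-1})$. Let $E$ be the lower modification of $P$ along
$m_f, \dots, m_{2f-1}$. Its degree is $\deg F_0 + 4f - 2f = \deg\cD$. Define
$\varphi$ and $\eta$ by (3). Near $x'$ the image of $\varphi$ is
$(t - x')P \subset E$. Near $x$ it is the lower modification of $P = E$ along
$m_{2f}$. Elsewhere $\varphi: \tau E \ra E(\infty)$ is an isomorphism. We get
a morphism $\PP^1 \ra Y_N$.

If $m_f$ is the image of $V_f(F_j \otimes k)$, then $E$ coincides with $P$ at
$x_0, \dots, x_{f-1}$ and with $F_j$ elsewhere. This is a point of $R_j$. So
the image of $\PP^1$ meets both $R_0$ and $R_1$, and the lemma follows.

\medskip
Now let $\iota N = N$. The inverse image under $\iota$ defines an involution
$\sigma$ of $Y_N$. Since $\iota x_i = x_{i+f}$, it exchanges $\lambda$ with
$\lambda'$ and $Z$ with $Z'$. So proposition 1 holds for $Z'$ as well, and the
curve $Z \cup Z'$ has only nodes.

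\begin{prop}
Assume that $\iota N = N$ and $Q \ge 49h_N^2$. Let $Y$ be a connected
component of $Y_N$ which meets $Z$. Let $R$ and $R'$ be any lines of $Z$ and
$Z'$, respectively, lying on $Y$. Then
\begin{quotation}
i) $R . R' \ge Q^2/(2h_N)$,

ii) the canonical class $K_Y$ is ample and $K_Y^2 \le 8h_N$,

iii) the divisor $R + R'$ is ample.
\end{quotation}
\end{prop}
{\sc Proof}. We restrict everything to $Y$. Each line meets the other family
in $Q^2 + 1$ points. Hence the two families have the same number $h \le h_N$
of lines. Call them $R_1, \dots, R_h$ and $R'_1, \dots, R'_h$. All row and
column sums of the matrix $M = (R_i . R'_j)$ are equal to $Q^2 + 1$. Put
$H = -\lambda - \lambda'$. By lemma 2 and proposition 1,
$$
K_Y = 2H, \quad Z + Z' = (Q - 1)H, \quad H . R_i = H . R'_j = Q - 1, \quad
H^2 = 2h .
$$

{\bf Step I}. Let $a, b \in {\mathbb R}^h$ be vectors whose coordinates have
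sum zero. The class $\theta = \sum a_iR_i + \sum b_jR'_j$ is orthogonal to
$H$. By the Hodge index theorem,
$$
\theta^2 = -2Q(|a|^2 + |b|^2) + 2\,a^tMb \le 0 .
$$
The same is true for $-b$, so $|a^tMb| \le Q(|a|^2 + |b|^2)$. We apply this to
$$
\theta = (R - Z/h) + (R' - Z'/h),
$$
for which $|a|, |b| \le 1$. It gives
\begin{equation}
R + R' = \frac{Q - 1}{h}\,H + \theta, \qquad \theta . H = 0, \qquad
-\theta^2 \le 8Q .
\end{equation}
It also gives $R . R' = (Q^2 + 1)/h + a^tMb \ge Q^2/h - 2Q$, which implies i).

{\bf Step II}. Let $\Gamma \subset Y$ be an irreducible curve and put
$n = H . \Gamma$. The divisor $Z + Z'$ is effective and has positive degree on
its own components, so $n \ge 0$. Suppose that $n = 0$. Then $\Gamma$ is
disjoint from $Z$ and $Z'$, whence $\lambda . \Gamma = \lambda' . \Gamma = 0$.
By the Hodge index theorem $\Gamma^2 < 0$, and by adjunction $\Gamma$ is a
smooth rational curve. By lemma 2 the tangent bundle of $Y$ is trivial on
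$\Gamma$. But it contains the tangent bundle of $\Gamma$, which has degree 2.
This contradiction shows that $n \ge 1$. Now ii) follows from Nakai's
criterion.

{\bf Step III}. By adjunction $\Gamma^2 \ge -2 - 2n$. For the projection
$\Gamma_0 = \Gamma - nH/(2h)$ of $\Gamma$ to the orthogonal complement of $H$
we get
$$
-\Gamma_0^2 \le 2 + 2n + n^2/2 \le 9n^2/2 .
$$
The intersection form is negative definite on this complement. By (5) and the
Cauchy--Schwarz inequality, $|\theta . \Gamma| \le 6n\sqrt{Q}$. Therefore
$$
(R + R') . \Gamma \ge n\Bigl(\frac{Q - 1}{h} - 6\sqrt{Q}\Bigr) > 0,
$$
because $\sqrt{Q} \ge 7h$. Taking $\Gamma = R$ and $\Gamma = R'$ we also get
$(R + R')^2 > 0$. Nakai's criterion gives iii).

\section{Main Theorem}

We begin with the range in which Nori's question has a positive answer. For
the topological fundamental group we use his weak Lefschetz theorem in the
following form.

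\begin{lemma}{\rm \cite{N}}.
Let $X$ be a smooth connected complex projective surface, $U$ a connected
complex manifold, and $U \ra X$ a locally biholomorphic map. Let $\Delta$ be a
non-zero effective divisor on $U$ with compact connected support such that
$\cO_U(\Delta)|_{\Delta}$ is ample. Then the image of $\pi_1(U)$ has finite
index in $\pi_1(X)$.
\end{lemma}

\begin{theorem}
Let $X$ be a smooth connected projective surface over an algebraically closed
field. Let $C \subset X$ be an irreducible curve with $\delta \ge 1$ nodes and
no other singularities, and let $\tilde C$ be its normalization. Assume that
$$
C^2 > 2\delta - 2\sqrt{2\delta - 1}.
$$
Then the closed normal subgroup $\Pi$ of the \'etale fundamental group of $X$
generated by the image of $\pi_1(\tilde C)$ has finite index. Over $\C$ the
same holds for the topological fundamental groups. In particular, if $C$ is
rational, then $\pi_1(X)$ is finite.
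\end{theorem}
{\sc Proof}. The argument is modelled on the Alon--Boppana bound for graphs
\cite{Ni}. Put $a = 2\delta - C^2$. The normal bundle of the immersion
$\tilde C \ra X$ has degree $-a$, and $a < 2\sqrt{2\delta - 1}$.

Let $X' \ra X$ be the connected Galois covering whose group $G$ is a finite
quotient of $\pi_1(X)/\Pi$ or, in the topological case, the whole of
$\pi_1(X)/\Pi$. The immersion lifts to $X'$, and $G$ permutes the images $C_i$
of the lifts simply transitively. Consider the graph whose vertices are the
$C_i$ and whose edges are the points over the nodes of $C$. It is regular of
valence $2\delta$. Let $A$ be its adjacency operator, a loop being counted
twice. For a finite sum $\Delta = \sum \zeta(i)C_i$ we have
$$
\Delta . C_i = (A\zeta)(i) - a\zeta(i).
$$

The regular tree of valence $2\delta$ covers a connected component of the
graph. The largest eigenvalue of the adjacency matrix of a ball in this tree
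tends to $2\sqrt{2\delta - 1}$ as the radius grows \cite{Ke}. Fix a ball for
which it exceeds $a$, and let $n$ be the number of its vertices. The
corresponding eigenvector is positive. Approximating it and clearing
denominators, we get a function $\xi$ on the ball with positive integer values
such that $A\xi > a\xi$ there. Extend $\xi$ by zero, so that $A\xi \ge a\xi$
on the whole tree. Let $\zeta$ be obtained by summing $\xi$ over the fibres of
the covering. This summation commutes with $A$. Hence $\Delta$ is a connected
effective divisor with at most $n$ components, and it has positive degree on
each of them.

In the topological case we apply lemma 4 to $U = X'$. In the \'etale case $X'$
is projective and $\Delta^2 > 0$. By the Hodge index theorem $\Delta$ meets
every translate $g\Delta$, $g \in G$. So $g$ takes one of the components of
$\Delta$ to a curve equal or adjacent to one of them. This gives
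$\#G \le n^2(2\delta + 1)$. Since $n$ depends only on $\delta$ and $a$, the
group $\pi_1(X)/\Pi$ is finite.

\medskip
Now we return to the surfaces of section 1. From now on
$$
N_1 = w_1 + \iota w_1, \qquad N = N_1 + w_2 + \iota w_2 .
$$

\begin{lemma}
There exist a connected component $Y$ of $Y_N$ which meets $Z$ and an
automorphism $s$ of $Y$ of order 4 such that the group $\langle s \rangle$
acts freely and $s$ exchanges $Z \cap Y$ with $Z' \cap Y$.
\end{lemma}
{\sc Proof}.

{\bf Step I}. We first find a $\sigma$-invariant component. Take a point
$y = (E, \varphi, \eta)$ of $Z \cap Z'$. The map
$\det\varphi: \tau\det E \ra (\det E)(2\infty)$ has the divisor $x + x'$.
After rescaling the basis of $\det E$ it is the multiplication by
$(t - x)(t - x')$. So the unit $\varepsilon$ which represents $d(y)$ satisfies
$$
(t - x)(t - x')\,\tau\varepsilon = \varepsilon .
$$
The polynomial $(t - x)(t - x')$ is $\iota$-invariant. Hence
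$\iota(\varepsilon)/\varepsilon$ is $\tau$-invariant, that is, it belongs to
$\cO_N^*$. Choose $g \in G_N$ whose reduced norm is
$\iota(\varepsilon)/\varepsilon$ at $w_1, w_2$ and 1 at
$\iota w_1, \iota w_2$. Then $\varepsilon\,\Nrd(g)$ is $\iota$-invariant.
Replacing $y$ by $yg$ we obtain
$$
d(\sigma y) = \iota\, d(y) = d(y).
$$
Both $y$ and $\sigma y$ lie on $Z$. By lemma 3 they lie in the same component
$Y$, and so $\sigma Y = Y$.

{\bf Step II}. Let $g \in G_N$ be an element of order 2 and reduced norm 1
which is trivial outside $w_2$. At $w_2$ we can take $-1$ if $p$ is odd and a
transvection if $p = 2$. By lemma 3 it preserves $Y$. Put
$s = g \circ \sigma$. It exchanges $Z$ with $Z'$, and $s^2$ is the action of
$g\,\iota(g)$. This is an element of order 2 in $\ker(G_N \ra G_{N_1})$. By
theorem 1 i) and lemma 1 it has no fixed points. Then $s$ and $s^3$ have no
fixed points either.

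\begin{theorem}
Let $p$ be a prime. There is a constant $c$ with the following property. For
infinitely many $\delta$, over every algebraically closed field of
characteristic $p$, there exist a smooth connected projective surface $X$ and
a curve $C \subset X$ such that
\begin{quotation}
i) $C$ is irreducible and rational, and its singularities are $\delta$ nodes,

ii) $C$ is ample and $C^2 \ge 2\delta - c\sqrt{\delta}$,

iii) $K_X$ is ample and $K_X^2 \le c$,

iv) the \'etale fundamental group of $X$ is infinite. More precisely, a
subgroup of index 4 has a continuous representation in $GL_2(\F_p[[t]])$ whose
image contains $SL_2(\F_p[[t]])$.
\end{quotation}
\end{theorem}
{\sc Proof}. The fundamental group of a proper variety does not change under
an extension of the algebraically closed ground field
\cite[exp.~X, cor.~1.8]{SGA}. So we work over $k$. Take $f$ with
$Q \ge 49h_N^2$, and take $Y$ and $s$ from lemma 5. Let $R \subset Y$ be a
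line of $Z$. We put
$$
X = Y/\langle s \rangle, \qquad C = \mbox{the image of } R \mbox{ in } X .
$$
The surface $X$ is smooth and projective, and $Y \ra X$ is \'etale of
degree 4.

Every automorphism of a projective line has a fixed point. So the stabilizer
of $R$ in $\langle s \rangle$ is trivial, and $R$ is the normalization of $C$.
The inverse image of $C$ is
$$
(R + sR) + (s^2R + s^3R).
$$
Here $R$ and $s^2R$ are disjoint lines of $Z$, while $sR$ and $s^3R$ are
disjoint lines of $Z'$. This curve has $4\,R . sR$ nodes and no other
singularities. We get property i) with $\delta = R . sR$, and also
$$
C^2 = 2\delta - 2Q .
$$

By proposition 2 both brackets are ample, so $C$ is ample. By the same
proposition $\delta \ge Q^2/(2h_N)$. Thus $2Q \le \sqrt{8h_N\delta}$, and
$\delta$ tends to infinity with $f$. Moreover, $K_X$ is ample and
$K_X^2 = K_Y^2/4 \le 2h_N$. Since the number $h_N$ in (1) does not depend on
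$f$, the properties ii) and iii) hold with $c = 3h_N$.

It remains to prove iv). Let $w$ be the point $t = 0$. For every $n$ the map
$Y_{N + nw} \ra Y_N$ is a torsor under $GL_2(\F_p[t]/t^n)$. These torsors
define a continuous homomorphism
$$
\rho: \pi_1(Y) \ra GL_2(\F_p[[t]]).
$$
The image of $\rho$ modulo $t^n$ is the stabilizer of a connected component of
$Y_{N + nw}$ lying over $Y$. This component maps onto $Y$, so it meets the
curve $Z$ of level $N + nw$. By lemma 3 its stabilizer contains
$SL_2(\F_p[t]/t^n)$. The image of $\rho$ is closed, and hence it contains
$SL_2(\F_p[[t]])$. The theorem is proved.

\medskip
{\sc Remark 1}. By property ii), in characteristic $p$ the term
$2\sqrt{2\delta - 1}$ of theorem 2 cannot be replaced by a function which
grows faster than $\sqrt{\delta}$. In particular, Nori's inequality
$C^2 > 2\delta$ cannot be weakened there to $C^2 > (2 - \epsilon)\delta$ for
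any $\epsilon > 0$. We do not know the best constant in front of
$\sqrt{\delta}$.

{\sc Remark 2}. Both the lines of $Z$ and the coverings $Y_{N + nw}$ are
produced by the Frobenius map. The construction gives no example in
characteristic zero. As far as we know, Nori's question for an irreducible
rational curve on a complex surface remains open.

\begin{thebibliography}{EKPR}

\bibitem[BG]{BG} E. Bachmat, E. Z. Goren, {\em On the non ordinary locus in
Hilbert--Blumenthal surfaces}, Math. Ann. 313 (1999), 475--506.

\bibitem[CKP]{CKP} Y.-G. Choi, W. Kim, J. Park, {\em On properness of moduli
stacks of $D^{\times}$-shtukas over ramified legs}, arXiv:2505.18977.

\bibitem[D]{D} V. G. Drinfeld, {\em Varieties of modules of $F$-sheaves},
Funct. Anal. Appl. 21 (1987), 107--122.

\bibitem[EKPR]{EKPR} P. Eyssidieux, L. Katzarkov, T. Pantev, M. Ramachandran,
{\em Linear Shafarevich conjecture}, Ann. of Math. 176 (2012), 1545--1581.

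\bibitem[GPP]{GPP} R. V. Gurjar, S. Paul, B. P. Purnaprajna, {\em On the
fundamental group of hyperelliptic fibrations and some applications}, Invent.
Math. 186 (2011), 237--254.

\bibitem[Ke]{Ke} H. Kesten, {\em Symmetric random walks on groups}, Trans.
Amer. Math. Soc. 92 (1959), 336--354.

\bibitem[Kn]{Kn} D. Knutson, {\em Algebraic spaces}, Lecture Notes in Math.
203, Springer, 1971.

\bibitem[Laf]{Laf} L. Lafforgue, {\em Chtoucas de Drinfeld et conjecture de
Ramanujan--Petersson}, Ast\'erisque 243 (1997).

\bibitem[Lau]{Lau} E. Lau, {\em On degenerations of $\cD$-shtukas}, Duke Math.
J. 140 (2007), 351--389.

\bibitem[LR]{LR} B. Lasell, M. Ramachandran, {\em Observations on harmonic
maps and singular varieties}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996),
135--148.

\bibitem[Ni]{Ni} A. Nilli, {\em On the second eigenvalue of a graph}, Discrete
Math. 91 (1991), 207--210.

\bibitem[N]{N} M. V. Nori, {\em Zariski's conjecture and related problems},
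Ann. Sci. \'Ecole Norm. Sup. 16 (1983), 305--344.

\bibitem[OAI]{OAI} OpenAI, {\em A surface counterexample to Shafarevich
holomorphic convexity}, preprint, 2026, github.com/openai/math.

\bibitem[SGA]{SGA} A. Grothendieck, {\em Rev\^etements \'etales et groupe
fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem[TX]{TX} Y. Tian, L. Xiao, {\em Tate cycles on some quaternionic
Shimura varieties mod $p$}, Duke Math. J. 168 (2019), 1551--1639.

\bibitem[V]{V} M.-F. Vign\'eras, {\em Arithm\'etique des alg\`ebres de
quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\end{thebibliography}

\end{document}
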